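# Euclidean Lattices and the Boundedness of Level Structures

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $X$ be a smooth connected complex quasi-projective variety and let $w\ge1$. A *variation of weight $w$* on $X$ will mean a polarizable variation of Hodge structure $V$ on a local system of free $\mathbb Z$-modules of finite rank, with Hodge types among $(p,w-p)$, $0\le p\le w$. We say that $V$ has *level $n$* if the monodromy acts trivially on $V/nV$. For $n\ge3$ the Siegel modular varieties $\mathcal A_g(n)$ and $\mathcal A_{1,d}(n)$ carry variations of weight 1 and level $n$.

Hulek [Hu] proved that $\mathcal A_{1,d}(n)$ is of general type if $n\ge4$ is prime to $d$, however large $d$ may be. In general one would like to know on which invariants the level depends that forces a moduli space to be hyperbolic. We prove two results which show that the rank of $V$ plays no role.

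**Theorem 0.1.** *For every smooth projective variety $\bar X$ there is a constant $c$ with the following property. If a non-constant variation of weight $w$ on a Zariski open subset of $\bar X$ has level $n$, then $n\le(2w)^{cw}$.*

The bound is independent of the rank, the polarization and the open subset. For instance, consider smooth projective varieties of given dimension over a given complex function field whose Hodge structures vary. Their full level structures are bounded, with no restriction on Betti numbers or bad reduction. The dependence on $w$ cannot be removed: for every odd prime $p$ there is an example over $\mathbb P^1$ of weight $p-2$ and level $p$ (Remark 1).

For abelian varieties, bounds depending on their dimension $g$ are due to Nadel [Na], Noguchi [No] and Hwang and To [HT]; see also [LY] for torsion points. Rousseau [Ro] obtained $n\le6g$ over curves of genus at most 1, and Brunebarbe [Br] obtained $6g$ times the gonality in general. The bounds of Litt [Li] and of Kadets and Litt [KL] for local systems of geometric origin do not involve the rank, but they depend on the open subset.

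**Theorem 0.2.** *There is an absolute constant $c$ with the following property. Suppose that $X$ carries a variation of weight $w$ and level $n>(2w)^{cw}$ whose period map has discrete fibres. Then for every projective compactification $\bar X$, every non-constant holomorphic map $\mathbb C\to\bar X$ has its image in $\bar X\setminus X$.*

Statements of this kind were known after passing to a cover which depends on $X$ and $V$ ([Na], [BB], [De]; compare [Br]).

By the classification of surfaces, the theorem implies that all curves and surfaces in $X$ are of general type. It also applies, with $w=1$, to every stratum of a Satake compactification. By Brody's theorem, the Satake compactifications of the Siegel modular varieties of all genera and polarization types are therefore Kobayashi hyperbolic above one absolute level.

The proofs use neither modular forms nor a moduli space. We rescale the Hodge metric along the canonical filtration of Stuhler [St] and Grayson [Gra], which makes the monodromy of short loops very small. We then invert $\bar\partial$ one scale at a time, in the manner of Vitushkin's localization and the fast multipole method [GR]. Finally we count holomorphic sections as zeros of a Fredholm determinant of Birman–Schwinger type (see [Si]).

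## 1. Bounded level

The main step towards Theorem 0.1 is the case of curves.

**Theorem 1.1.** *For every compact Riemann surface $C$ there is a constant $c$ such that $n\le(2w)^{cw}$ for every finite set $S\subset C$ and every non-constant variation of weight $w$ and level $n$ on $C\setminus S$.*

We put $\lambda=\log n$ and may assume $\lambda\ge6$. The proof needs three lemmas, in which $\lesssim$ denotes inequality up to an absolute constant.

Let $\sigma(M)=(\sigma_1\ge\sigma_2\ge\dots)$ denote the singular values of a linear map. For decreasing sequences, $a\prec b$ means $\sum_{i\le k}a_i\le\sum_{i\le k}b_i$ for all $k$. This implies $\sum\phi(a_i)\le\sum\phi(b_i)$ for every increasing convex $\phi$. Recall also that $\log\sigma(MM')\prec\log\sigma(M)+\log\sigma(M')$.

Let $\Lambda$ be a Euclidean lattice, and plot the points $(\operatorname{rank},-\log\operatorname{covol})$ of its primitive sublattices. By [St], [Gra] each vertex of the upper convex hull comes from a unique sublattice, and these form a flag $0=\Lambda_0\subset\dots\subset\Lambda_s=\Lambda$. Let $\mu_1>\dots>\mu_s$ be the slopes of the polygon. Let $\mu$ be the operator which equals $\mu_j$ on the orthogonal complement of $\Lambda_{j-1}$ in $\Lambda_j\otimes\mathbb R$. For $\beta\ge1$ we define
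$$|v|_\beta=|e^{(1-\beta)\mu}v|.$$
This construction is compatible with orthogonal sums. Multiplying $|\cdot|$ by $c$ multiplies $|\cdot|_\beta$ by $c^\beta$.

**Lemma 1.2.** *Let $M:\Lambda\to\Lambda'$ be a homomorphism of Euclidean lattices, and let $\sigma^\beta(M)$ be its singular values for the norms $|\cdot|_\beta$. Then $\log\sigma^\beta(M)\prec\beta\log\sigma(M)$.*

*Proof.* First let $M$ be an isomorphism, and use it to identify the lattices. Join the two norms by $|v|_t=|e^{tB}v|_0$, $0\le t\le1$, where $B$ is self-adjoint with eigenvalues $\log\sigma_i(M)$.

Define the velocity $Y$ of a family of Euclidean norms by $\frac d{dt}|v|^2=2\langle Yv,v\rangle$ with $Y$ self-adjoint. The logarithmic derivative of the norm of a $k$-vector is at most the sum $s_k(Y)$ of the $k$ largest eigenvalues of $Y$. It therefore suffices to show that the rescaled family is continuous and piecewise smooth, with $s_k(Y)\le\beta s_k(B)$.

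Only finitely many sublattices can occur in the flags, and their covolumes are real analytic in $t$. Hence $[0,1]$ splits into finitely many intervals in whose interiors the flag is constant. At an end point the flag loses exactly those steps where two slopes become equal, so $\mu$ is continuous.

Inside an interval write $|v|_t=|g_tv|$, where $g_t$ maps the flag to the standard flag of a fixed orthogonal sum. Then $\dot gg^{-1}$ is block upper triangular, with symmetric part $B$ in these coordinates. The normalized trace of its $j$-th diagonal block is $-\dot\mu_j$. Replacing $g$ by $e^{(1-\beta)\mu}g$ we find
$$Y=\big(e^{-(\beta-1)|\mu_i-\mu_j|}B_{ij}\big)_{ij}+(\beta-1)B^0,$$
where $B^0$ consists of the scalar parts of the diagonal blocks of $B$. The first term is the average of $e^{iu\mu}Be^{-iu\mu}$ for a Cauchy distribution in $u$. The matrix $B^0$ is the average of the conjugates of $B$ by block diagonal orthogonal matrices. Since $s_k$ is convex and homogeneous, $s_k(Y)\le\beta s_k(B)$.

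For general $M$, multiply the norm of $\Lambda'$ by $c$ and apply the first case to the automorphism $(v,v')\mapsto(v,v'+Mv)$ of $\Lambda\oplus\Lambda'$. For $k\le\operatorname{rank}M$ and $c\to\infty$, the norm of its $k$-th exterior power is asymptotic to $c^k\prod_{i\le k}\sigma_i(M)$. After rescaling it is asymptotic to $c^{\beta k}\prod_{i\le k}\sigma_i^\beta(M)$. The assertion follows. $\Box$

We rescale twice, first with $\beta=2$ and then with $\beta=6$. The resulting norms and singular values are marked by $'$ and $''$. Put
$$\omega(t)=\min(\lambda,\log(1+t)),\qquad\Omega(s)=\int_0^s\omega(t)\frac{dt}t,\qquad m(a)=\int_0^a\min(t^2,t,\lambda)\,dt,$$
and for a linear map put $\Omega(M)=\sum_i\Omega(\sigma_i''(M))$. The functions $m(a)$ and $\Omega(e^a)$ are increasing and convex. Moreover
$$\tfrac13\min(a^3,a)\le m(a)\le\min(a^3,a^2,\lambda a),\qquad m(ca)\le c^3m(a)\quad(c\ge1),$$
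$$\Omega(s)\le s,\qquad\Omega(e^a)\lesssim m(a)\quad(a\ge1).$$

**Lemma 1.3.** *Let $\ell_1\ge\ell_2\ge\dots\ge0$, and let $\tau:\Lambda\to\Lambda'$ be an isomorphism of lattices with $\log\sigma(\tau)\prec\ell$.*

(i) *Let $\tau^\circ$ be obtained from $\tau$ by replacing each $\sigma_i''$ by $\min(\sigma_i'',e)$. Then $\Omega(\tau-\tau^\circ)\lesssim\sum m(\ell_i)$.*

(ii) *Let $T\equiv1\bmod n$ be an automorphism of $\Lambda$ with $\log\sigma(T)\prec\ell$. Then $\Omega(n\tau(T-1))\lesssim\sum m(\ell_i)$.*

*Proof.* (i) The left side is $\lesssim\sum m(\log^+\sigma_i''(\tau))$, and $\log\sigma''(\tau)\prec12\ell$ by Lemma 1.2.

(ii) Put $x_j=T^{2^j}-1$. Then $\log\sigma(x_j)\prec1+2^j\ell$. Since $x_j/n$ is integral, Lemma 1.2 gives
$$\log\sigma'(x_j)\prec2+2^{j+1}\ell-\lambda.$$
As $\lambda\ge6$, the number $d_j$ of indices with $\sigma_i'(x_j)>1/2$ satisfies
$$d_j\le\sum_i(\log\sigma_i'(x_j)+2)_+\le2\sum_i(2^j\ell_i-1)_+.$$

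Let $Y_j$ be a subspace of codimension $d_j$ on which $x_j$ has $'$-norm at most $1/2$. We have $x_{j+1}=(2+x_j)x_j$, so $|x_{j+1}v|'\ge\frac32|x_jv|'$ whenever $x_jv\in Y_j$. If this holds for all $j<J$ and $v\in Y_J$, then $|x_0v|'\le(2/3)^J|v|'$. Hence the number of indices with $\sigma_i'(T-1)>(2/3)^J$ is at most
$$\sum_{j\le J}d_j\le4\sum_i(2^J\ell_i-1)_+\lesssim8^J\sum_im(\ell_i).$$
Put $e_i=\min(1,\sigma_i'(T-1))$. Since $8(2/3)^6<1$, summation over $J$ gives $\sum e_i^6\lesssim\sum m(\ell_i)$.

Next, $\log\sigma'(\tau)\prec2\ell$ and $\log^+\sigma'(T-1)\prec1+2\ell$. Therefore
$$\log\sigma'(\tau(T-1))\prec(1+4\ell_i+\log e_i)_i.$$
Applying Lemma 1.2 to the integral map $\tau(T-1)/n$ we obtain
$$\Omega(n\tau(T-1))\le\sum_i\Omega(e^{6+24\ell_i}e_i^6).$$
The $i$-th term is $\lesssim e_i^6$ if $\ell_i\le1$, and $\lesssim m(\ell_i)$ otherwise. $\Box$

Now let $\mathcal X$ be a finite, totally ordered orthogonal sum of Hilbert spaces. An operator is *triangular* if it maps every summand into the sum of the later ones. An *elementary* operator of size $t\ge0$ is an operator $t\langle\cdot,b\rangle a$, where each of the unit vectors $a,b$ lies in a single summand.

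**Lemma 1.4.** *Let $U,D,H$ be bounded triangular operators with $UH=UD=HD=H^2=0$. Assume that the norms of the blocks in each column of $U$, and in each row of $D$, add up to at most $1/2$. For $j=1,2$ let $W_j$ be a sum of elementary operators with summable sizes $t_\nu$, $\nu\in I_j$, those in $W_1$ being triangular. Then*
$$\lambda\dim\ker(1-U-D-H-W_1-W_2)\lesssim(1+\|H\|)\Big(\sum_{I_1}\omega(t_\nu)+\sum_{I_2}\omega(nt_\nu)\Big).$$

*Proof.* Put $s_\nu=t_\nu$ on $I_1$ and $s_\nu=nt_\nu$ on $I_2$. Omitting a term changes the dimension of the kernel by at most 1. We may thus omit all terms with $\omega(s_\nu)=\lambda$ and assume $\omega(s_\nu)=\log(1+s_\nu)$ throughout.

The inverse of $1-U-D-H$ is
$$R=(1-D)^{-1}(1+H)(1-U)^{-1}.$$
By assumption the vectors $\tilde a_\nu=(1-U)^{-1}a_\nu$ and $\tilde b_\nu=(1-D^*)^{-1}b_\nu$ have norm at most 2. Consider
$$F(\zeta)=\det\Big(1-R\sum_\nu\zeta_\nu\langle\cdot,b_\nu\rangle a_\nu\Big)=\det\Big(1-\big(\zeta_{\nu'}^{1/2}\zeta_\nu^{1/2}\langle(1+H)\tilde a_\nu,\tilde b_{\nu'}\rangle\big)_{\nu'\nu}\Big).$$
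The last matrix is the product of $1+H$ with two Hilbert–Schmidt operators, and has trace norm at most $4(1+\|H\|)\sum|\zeta_\nu|$. This number bounds $\log|F|$.

Moreover $F$ is affine in each variable. Enlarging the range of one variable from $|\zeta_\nu|\le1$ to $|\zeta_\nu|\le s_\nu$ therefore multiplies the supremum of $|F|$ by at most $s_\nu$. So for $|\zeta_\nu|\le s_\nu$ we have
$$\log|F(\zeta)|\le\sum\log^+s_\nu+4(1+\|H\|)\sum\min(1,s_\nu)\lesssim(1+\|H\|)\sum\omega(s_\nu).$$

In particular this bounds $\log|\det(1-R(W_1+zW_2))|$ on $|z|=n$. This determinant is an entire function of $z$. It equals 1 at $z=0$, because $RW_1$ is nilpotent. Its order of vanishing at $z=1$ is at least the dimension of the kernel. Jensen's formula finishes the proof. $\Box$

*Proof of the theorem.* From now on implied constants may depend on $C$, but not on $S$, $V$, $w$ or $n$.

We recall some standard facts ([Gri], [Sch], [CKS]). The local monodromies are quasi-unipotent and trivial mod $n$, hence unipotent. Let $\mathcal V$ be Deligne's extension of $V\otimes\mathcal O$ to $C$. The Hodge bundles extend to subbundles $F^p\subset\mathcal V$.

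Let $h$ be the Hodge metric and $\theta$ the Higgs field. Put $A=\theta+\theta^*$, so that $d|v|^2=-2\langle Av,v\rangle$ for flat $v$. The Chern forms of the $F^p$ are non-negative, compute their degrees, and add up to $|A|^2d\mathrm{vol}/4\pi$. Hence
$$E:=\int_C|A|^2=4\pi\sum_{p=1}^w\deg F^p.$$
If $E=0$, the monodromy is finite, hence trivial, and $V$ is constant. So $E>0$. For fixed $V$, the form $A$ is bounded by a multiple of the Poincaré metric, and the Hodge norm of the logarithm of a local monodromy tends to 0 at its puncture.

Fix a Hermitian line bundle $L$ on $C$ of degree $g(C)-1$ without cohomology. By Riemann–Roch, $h^0(\mathcal V\otimes L)\ge\chi(F^p\otimes L)=\deg F^p$. We shall prove
$$h^0(\mathcal V\otimes L)\lesssim E\,\frac{\log\lambda}\lambda.\tag{1}$$
This gives $\lambda/\log\lambda\lesssim w$, which is the theorem.

We begin with a construction which involves only $L$. Let $G$ be the inverse of $\bar\partial$ on $L$. Its kernel is $O(1/\operatorname{dist})$. Scale a conformal metric on $C$ so that all balls of radius 100 lie in holomorphic charts in which the metric is $C^2$-close to Euclidean.

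Put $r_k=Q^{-k}$ for $1\le k\le K$. Here $Q\ge2$ will be fixed in Claim 1, and $K$ will tend to infinity. Let $X_k$ be a maximal $r_k$-separated subset of $C$. We regard the $X_k$ as disjoint and call their elements *nodes of depth $k$*.

For $x\in X_k$ let $B_x(a)$ be the ball of radius $ar_k$ about $x$. Choose a partition of unity $(\chi_x)_{x\in X_k}$ with supports in $B_x(2)$. Choose also functions $\psi_x$ which equal 1 on $B_x(10)$ and are supported in $B_x(11)$. All these have values in $[0,1]$ and gradients $O(1/r_k)$. To $x$ we attach two Hilbert spaces:

- $\mathcal H_x$, the holomorphic $L^2$ sections of $L$ on $B_x(4)$, with norm $r_k^{-1/2}\|\cdot\|_{L^2}$;
- $\mathcal U_x$, the $L$-valued $L^2$ forms of type $(0,1)$ supported in $B_x(2)$, with norm $r_k^{1/2}\|\cdot\|_{L^2}$.

For a section $\varphi$ put $\Pi_x\varphi=G(\varphi\,\bar\partial\psi_x)$. On $B_x(10)$ this is holomorphic and equals $\varphi-G(\psi_x\bar\partial\varphi)$. With $G_k=\sum_{x\in X_k}\chi_xG\psi_x$ we get
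$$\varphi=\sum_{x\in X_k}\chi_x\Pi_x\varphi+G_k\bar\partial\varphi.\tag{2}$$
This also holds for $k=0$ if we put $X_0=\emptyset$ and $G_0=G$.

For $f\in\bigoplus\mathcal H_x$ and $u\in\bigoplus\mathcal U_x$ write $f^k=\sum_{X_k}\chi_xf_x$ and $u^k=\sum_{X_k}u_x$. These are zero for $k=0$ and $k=K+1$. For $x\in X_k$ define
$$(Pf)_x=\Pi_xf^{k+1},\qquad(P_0f)_x=\Pi_xf^k,\qquad(Df)_x=\Pi_xf^{k-1},\qquad(\delta f)_x=\chi_x\bar\partial f^k,$$
$$(H_0u)_x=\Pi_xG_{k-1}u^k,\qquad(H_1u)_x=\Pi_xG_ku^{k+1},\qquad H=H_0+H_1,$$
$$(Uu)_x=\chi_x\sum_{x'\in X_k}\bar\partial\chi_{x'}\cdot G\big((\psi_x-\psi_{x'})u^{k+1}\big).$$
From $\sum\bar\partial\chi_{x'}=0$, and from (2) applied to $f^{k+1}$ and to $f^k$, we obtain
$$\delta P=U\delta,\qquad P=P_0P+H_1\delta,\qquad P_0=DP+H_0\delta.\tag{3}$$

Join $x\in X_k$ by an edge to each $y\in X_k\cup X_{k+1}$ at distance at most $20r_k$. For fixed $Q$ this graph is connected and has bounded valence.

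**Claim 1:** For suitable $Q$, the block norms in each column of $U$ and in each row of $D$ add up to at most $1/2e$. The non-zero blocks of all the above operators connect nodes at bounded distance in the graph. Their singular values satisfy $\sigma_j\lesssim e^{-cj}$ for some $c>0$.

The constants in the first assertion are independent of $Q$. Let $x\in X_k$ and $y\in X_{k+1}$. For $f_x\in\mathcal H_x$ we have
$$\sup_{B_y(4)}|\Pi_y(\chi_xf_x)|\lesssim\sup|\chi_xf_x|\lesssim r_k^{-1}\|f_x\|_{L^2}.$$
Thus $\|D_{yx}\|\lesssim Q^{-1/2}$.

In each non-zero term of $(Uu)_x$ the function $\psi_x-\psi_{x'}$ vanishes on $B_x(6)$. Hence $G((\psi_x-\psi_{x'})u_y)$ is holomorphic there, and on $B_x(5)$ it is
$$\lesssim r_k^{-1}\|u_y\|_{L^1}\lesssim Q^{-1}\|u_y\|_{L^2}.$$
Thus $\|U_{xy}\|\lesssim Q^{-1/2}$. In both cases only boundedly many $x$ occur for given $y$. This proves the first assertion, and we now fix $Q$.

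The second assertion follows from the supports, since $X_1$ is a fixed finite set. For the third, note that the blocks of $P,P_0,D,\delta$ factor through the restriction of holomorphic sections from $B(4)$ to $B(2)$. Those of $H_0,H_1$ factor through the restriction from $B(9)$ to $B(4)$, and each term of $U$ through that from $B(5)$ to $B(2)$. These restrictions have exponentially decreasing singular values. The other factors are bounded, since $G_k$ has norm $O(r_k)$ on $L^2$. This proves Claim 1.

We now bring in $V$. Choose a base point $p_x\in B_x(1)$ for each node. At depth $K$ we require $\operatorname{dist}(p_x,S)\ge r_K/2$. Realize each edge $\mathsf e$ by the geodesic segment between its base points. Let $\rho_1\ge\rho_2\ge\dots$ be the singular values of $A:V_{\mathbb R}\to V_{\mathbb R}\otimes T^*C$, so that $\sum\rho_i^2=|A|^2$. Put $\ell_i(\mathsf e)=\int_{\mathsf e}\rho_i$. Differentiating the norms of flat $k$-vectors shows that the parallel transport $\tau$ along $\mathsf e$ satisfies $\log\sigma(\tau)\prec\ell(\mathsf e)$.

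**Claim 2:** The base points can be chosen so that the segments avoid $S$ and
$$\sum_{\mathsf e}\sum_im(\ell_i(\mathsf e))\lesssim E\log\lambda.$$

Choose them independently and uniformly at random among the admissible points, with $K$ so large that the punctures are far apart on the scale $r_K$. Almost surely the segments avoid $S$. For an edge starting at $x\in X_k$, the point dividing the segment in a given ratio has a density $\lesssim r_k^{-2}$ supported in $B_x(30)$. By convexity of $m$, the expected value of the sum is
$$\lesssim\sum_i\int_C\sum_kr_k^{-2}m(r_k\rho_i)\le\sum_i\int_C\rho_i^2\sum_k\min\Big(r_k\rho_i,\,1,\,\frac\lambda{r_k\rho_i}\Big)\lesssim E\log\lambda.$$
This proves Claim 2.

Let $V_x$ be the complexified fibre at $p_x$, with the norm $h''$. Let $\tau_{xy}:V_y\to V_x$ be the transport along a fixed shortest chain of edges. For an operator $B$ with blocks $B_{xy}$, let $B^\tau$ have the blocks $\tau_{xy}\otimes B_{xy}$. For two of our operators $B$ and $\tilde B$, the difference $B^\tau\tilde B^\tau-(B\tilde B)^\tau$ is a sum of terms
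$$(\tau_{xy}\tau_{yz}-\tau_{xz})\otimes B_{xy}\tilde B_{yz},$$
which we call *defects*. The first factor is $\tau_{xz}(T-1)$, where $T$ is the monodromy of a closed chain of boundedly many edges.

**Claim 3:** The space $H^0(\mathcal V\otimes L)$ embeds into the space of solutions $\xi=(f,u)$ of an equation
$$\xi=(U^\tau+D^\tau+H^\tau+W_2)\,\xi\qquad\text{in }\ \mathcal X=\bigoplus V_x\otimes\mathcal H_x\oplus\bigoplus V_x\otimes\mathcal U_x.\tag{4}$$
Here $W_2$ is a signed sum of defects, boundedly many for each node, and of *puncture terms* $M\otimes B$. For fixed $V$ and $K\to\infty$, the number of puncture terms stays bounded, $\|M\|''\to0$, and $\sigma_j(B)=O(e^{-cj})$.

For $x\in X_K$ we trivialize $\mathcal V$ on $B_x(20)$, with fibre $V_x$. If $B_x(40)$ misses $S$ we use flat sections. Otherwise let $z$ be a coordinate centred at the puncture and $N$ the residue. We then use Deligne's frame, which consists of the flat sections multiplied by $\exp(N\log(z/z(p_x)))$.

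For $x,y\in X_K$ at distance at most $13r_K$, let $g_{xy}$ be the transition function on $B_y(2)$. If both frames are flat, then $g_{xy}=\tau_{xy}$. Otherwise $g_{xy}=\tau_{xy}\exp(b_{xy}N)$ with a uniformly bounded function $b_{xy}$, by our choice of base points. In this case the segment is homotopic to a path of length $O(r_K)$ which stays at distance $\gtrsim r_K$ from the puncture. So $\|\tau_{xy}\|$ stays bounded as $K\to\infty$, while $\|N\|\to0$. A fixed multiple of $N$ is integral, so by Lemma 1.2 both statements hold for $\|\cdot\|''$ as well.

Given a section $s$, let $f_x$ be $s$ in these frames for $x\in X_K$. Define $f$ at smaller depths recursively by $f=P^\tau f$, and put $u=\delta^\tau f$. The map $s\mapsto(f,u)$ is linear and injective. At depth $K$ we have
$$u_x=\chi_x\sum_y\bar\partial\chi_y\,(\tau_{xy}-g_{xy})f_y,\qquad f_x=(P_0^\tau f)_x+\sum_y\Pi_x\big(\chi_y(g_{xy}-\tau_{xy})f_y\big).$$
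Expanding the exponentials turns both sums into puncture terms.

At depths less than $K$, the identities (3) give, up to defects applied to $f$,
$$u=\delta^\tau P^\tau f\equiv U^\tau u,\qquad f=P^\tau f\equiv P_0^\tau f+H_1^\tau u.$$
Since $D$ only involves the components of depth less than $K$, we have at all depths
$$P_0^\tau f\equiv D^\tau P^\tau f+H_0^\tau u=D^\tau f+H_0^\tau u.$$
Together these equations are (4). This proves Claim 3.

We can now apply Lemma 1.4. Order the summands of $\mathcal X$ by taking first the $u$-components, by decreasing depth, and then the $f$-components, by increasing depth. Replace each $\tau_{xy}$ in $U^\tau,D^\tau,H^\tau$ by $\tau_{xy}^\circ$, which has norm at most $e$. By Claim 1 the resulting operators satisfy the hypotheses of the lemma. The remainder $W_1$ is a sum of triangular terms $(\tau_{xy}-\tau_{xy}^\circ)\otimes B_{xy}$.

A term $M\otimes B$ is a sum of elementary operators of sizes $\sigma_i(M)\sigma_j(B)$. If $\sigma_j(B)\lesssim e^{-cj}$, comparison with an integral gives
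$$\sum_{i,j}\omega\big(\sigma_i''(M)\sigma_j(B)\big)\lesssim\Omega(M).$$
We estimate the terms of $W_1$ by Lemma 1.3 (i) and the defects by Lemma 1.3 (ii). In each case $\ell$ is the sum of the $\ell(\mathsf e)$ over the chain in question. The chains have bounded length, and each edge occurs in boundedly many terms. The puncture terms contribute $o(1)$ as $K\to\infty$. Hence
$$\lambda\,h^0(\mathcal V\otimes L)\lesssim\sum_{\mathsf e}\sum_im(\ell_i(\mathsf e))+o(1).$$
Together with Claim 2 this gives (1). $\Box$

*Proof of Theorem 0.1.* Let $C_0\subset\bar X$ be a smooth linear section of dimension 1. In the above proof the metric, the bundle $L$ and the operator $G$ can be chosen to vary continuously with the curve. So one constant works for all linear sections $C$ close to $C_0$. The tangent lines of these curves fill an open subset of $\mathbb P(T\bar X)$. The Higgs field of a non-constant variation of level $n\ge3$ is holomorphic and non-zero, hence it is non-zero on one of these curves. Now apply Theorem 1.1. $\Box$

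**Remark 1.** Let $p$ be an odd prime. Let $T_0$ and $T_\infty$ be the companion matrices of $(x^p-1)/(x-1)$ and $(x-1)^{p-1}$. They agree mod $p$, and $T_0^p=1$. Consider the hypergeometric local system on $\mathbb P^1\setminus\{0,1,\infty\}$ with monodromies $T_0$ at $0$ and $T_\infty^{-1}$ at $\infty$. Its pull-back under $t\mapsto t^p$ is trivial mod $p$ and has infinite monodromy. Over $\mathbb Q$ this pull-back is a summand of the variation $H^{p-2}$ of the Dwork family $\sum_{i=1}^px_i^p=pt\prod x_i$ (see [Ka]). So level $w+2$ occurs over $\mathbb P^1$ for infinitely many $w$.

## 2. Hyperbolicity

In this section we treat entire curves.

**Theorem 2.1.** *Let $X\subset\bar X$ carry a variation of weight $w$ and level $n$ whose period map has discrete fibres. If there is a non-constant holomorphic map $\gamma:\mathbb C\to\bar X$ which meets $X$, then $n\le(2w)^{cw}$ with an absolute constant $c$.*

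We shall replace the global sections of Section 1 by sections on a large disc which are very small near its boundary.

*Proof of the theorem.* We again assume $\lambda\ge6$. Constants in $O(\cdot)$ may now depend on $V$ and $\gamma$, whereas those in $\lesssim$ are absolute.

After resolving the Zariski closure of the image and shrinking $X$, we may assume that $\gamma$ is Zariski dense and that the boundary is a normal crossing divisor in the smooth variety $\bar X$. Pull $V$ back to $\mathbb C\setminus S$, where $S=\gamma^{-1}(\bar X\setminus X)$ is discrete. Let $E(t)$ be the integral of $|A|^2$ over $\Delta_t=\{|z|<t\}$. Composing $\gamma$ with the exponential function makes it periodic, so that $t=O(E(t))$ for large $t$.

The line bundle $\bigotimes\det F^p$ is big on $\bar X$, because the period map is generically immersive [Br, Section 2]. Some power of it therefore has a non-zero section which vanishes on the boundary. Its Hodge norm is bounded, since the Hodge metric has at most logarithmic growth [CKS]. After a translation we may assume that it does not vanish at $\gamma(0)$. Jensen's formula then gives
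$$\int_0^R\#(S\cap\Delta_t)\frac{dt}t=O(E(R)\log R).\tag{5}$$

Write $E=E(R)$ and $\varepsilon=E^{-0.1}$. There are arbitrarily large $R$ with $E((1+5\varepsilon)R)\le2E$, since otherwise $E(t)$ would become infinite at a finite radius. We take such an $R$ and rescale the coordinate so that $R=1$.

By (5) there are $O(E^2)$ punctures in $\Delta_{1+4\varepsilon}$. Put $\eta=E^{-3}$. By the Cauchy–Schwarz inequality we can choose radii
$$a_0\in[1,1+\varepsilon],\qquad a_1\in[1+2\varepsilon,1+3\varepsilon]$$
such that both circles $|z|=a_i$ have distance at least $\eta$ from $S$, and $|A|$ has integral $O(E^{0.6})$ over them. In the same way we find a radial segment from $0$ to $|z|=a_1$ which avoids $S$ and satisfies the same bound. Within $\eta/2$ of the two circles $|A|=O(1/\eta)$, by the Poincaré bound. Transport from the origin and Lemma 1.2 now show that there $h$ and $h''$ differ by a factor at most $\exp(O(E^{0.6}))$.

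Choose $F=F^p$ with $\int_{\Delta_1}c_1(F,h)\ge E/4\pi w$, and let $q$ be its rank. For a section $s$ let $\|s\|_i^2$ be the mean of $|s|^2$ over $|z|=a_i$. Put $Z=E^{0.7}$.

**Claim 1:** For large $E$ there is a space $\mathcal K$ of holomorphic sections of $F$ on $\Delta_{a_1}$, of dimension $\lfloor E/8\pi w\rfloor$, on which $\|s\|_0\ge e^Z\|s\|_1$.

A smooth positive definite matrix function on a circle factors as $\Phi^*\Phi$, with $\Phi$ holomorphic and invertible in the disc [WM]. Hence $F$ has a holomorphic frame $e_1,\dots,e_q$ on $\Delta_{a_1}$ which is orthonormal on the boundary. Put $b=\log(a_1/a_0)$, which is comparable to $\varepsilon$. The mean of $\log|e_1\wedge\dots\wedge e_q|$ over $|z|=a_0$ is
$$I=\int_{a_0}^{a_1}\frac{dt}t\int_{\Delta_t}c_1(F,h)\ge\frac{bE}{4\pi w}.$$

Let $\kappa_1\ge\kappa_2\ge\dots$ be the singular values of the restriction from the Hardy space, with norm $\|\cdot\|_1$, to the inner circle. Multiplication by $z/a_1$ is an isometry of the Hardy space onto a subspace of codimension $q$, and it multiplies $\|\cdot\|_0$ by $e^{-b}$. By the minimax principle, $\kappa_{j+q}\le e^{-b}\kappa_j$. Let $d$ be the number of $\kappa_j$ exceeding $e^Z$. For $j>d$ we get $\log\kappa_j\le Z+b-b(j-d)/q$. Hence, as $l\to\infty$,
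$$\sum_{j\le ql}\log\kappa_j\le ql(Z+b)+bld-\tfrac12bql^2+o(l).$$

On the other hand, the sections $(z/a_1)^je_i$ with $0\le j<l$ are orthonormal for $\|\cdot\|_1$. Their Gram determinant for $\|\cdot\|_0$ is $e^{-bql(l-1)}$ times a block Toeplitz determinant, whose symbol is the Gram matrix of the $e_i$. By concavity of the logarithm this Toeplitz determinant is at least $e^{2lI}$ (Szegő's inequality). Hence
$$\sum_{j\le ql}\log\kappa_j\ge lI-\tfrac12bql^2.$$
Comparing the two estimates gives $d\ge(I-qZ)/b-q\ge E/4\pi w-O(E^{0.8})$. This proves Claim 1.

**Claim 2:** If $\eta^3\le a_1-|z|\le3\eta^3$, then $|s(z)|\le E^{O(1)}\|s\|_1$.

The curvature of $h$ is $O(|A|^2)$, so the Laplacian of $\log|s|$ is at least $-O(|A|^2)$. This persists across $S$, where $|s|$ grows at most logarithmically. Thus $\log|s(z)|$ is bounded by the Poisson integral of $\log|s|$ plus a multiple of the Green potential of $|A|^2$. The Poisson integral is at most $\log\|s\|_1+O(\log E)$. The boundary collar of width $\eta/2$ contributes $O(\eta^{-2}\eta^3)$ to the potential. On the rest of the disc the Green function is $O(\eta^2)$, which contributes $O(\eta^2E)$. This proves Claim 2.

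Now extend the local system and its metric from $\Delta_{a_1}$ to $\mathbb P^1$, minus finitely many points, by reflection in the boundary circle. The extension has level $n$, and $\int|A|^2\le4E$. We construct the operators of Section 1 for $C=\mathbb P^1$ and $L=\mathcal O(-1)$, trivialized over $\Delta_2$. The estimates for $W_1$ and the defects used only the local system and its piecewise smooth metric, so they remain valid.

**Claim 3:** The space $\mathcal K$ embeds into the space of solutions of an equation obtained from (4) by replacing some rows of the operators by zero and adding $E^{O(1)}$ elementary operators of size at most $e^{-Z/2}$ to $W_2$.

Put $a=a_1-2\eta^3$ and let $\Sigma$ be the circle $|z|=a$. Choose $k_0$ such that $r=r_{k_0}$ is comparable to $\eta^4$, and take $K>k_0$.

For $s\in\mathcal K$, the recursion of Section 1 defines $f_x$ and $u_x$ at all nodes of depth at least $k_0$ in $\Delta_{a+\eta^3}$, since it only involves nodes at distance $O(r)$. Near $\Sigma$ and near the inner circle there are no punctures. At these depths it follows that there $f_x$ is simply $s$ in a flat frame, $u_x=0$, and all defects vanish.

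Call a node of depth $k\ge k_0$ *outer* if its distance from $\Delta_a$ exceeds $20r_k$. We define $\xi(s)=(f,u)$ by the following modifications:

- at outer nodes put $f_x=0$, and also $u_x=0$ if the depth exceeds $k_0$;
- at depths less than $k_0$ put $f=P^\tau f$;
- at depths at most $k_0$ put $u=\delta^\tau f$.

The derivation of (4) still applies at depths less than $k_0$. It also applies at depth $k_0$, except within distance $O(r)$ of $\Sigma$. At a node of larger depth which is not outer, $D$ involves only nodes which are not outer. The modifications do not affect the other terms there, so (4) holds again.

There remain the outer nodes of depth greater than $k_0$, where $\xi(s)$ vanishes, and the nodes of depth $k_0$ near $\Sigma$. We replace the corresponding rows by zero. This removes the puncture terms outside $\Delta_{a_1}$. Equation (4) then holds up to an error $\xi_\Sigma(s)$, namely the component of $\xi(s)$ at the nodes of depth $k_0$ near $\Sigma$.

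Let $\xi_0(s)$ be the component of $\xi(s)$ at the nodes of depth $k_0$ within distance $r$ of the inner circle. By Claim 2 and the comparison of $h$ with $h''$,
$$\|\xi_\Sigma(s)\|\le e^{O(E^{0.6})}\|s\|_1,\qquad\|\xi_0(s)\|\ge e^{-O(E^{0.6})}\|s\|_0.$$
In particular $\xi$ is injective on $\mathcal K$. By Claim 1 we can write $\xi_\Sigma(s)=W\xi_0(s)$ with an operator $W$ of rank at most $E$ and norm at most $e^{-Z/2}$. It has $O(r^{-4})=E^{O(1)}$ blocks. This proves Claim 3.

Replacing rows by zero preserves the hypotheses of Lemma 1.4, and the added terms contribute $o(1)$ as $E\to\infty$. Letting $K\to\infty$ as in Section 1, we obtain
$$\lambda\left\lfloor\frac E{8\pi w}\right\rfloor\lesssim E\log\lambda+o(1).$$
Since $E$ can be arbitrarily large, $\lambda/\log\lambda\lesssim w$. This proves Theorem 2.1, and hence Theorem 0.2. $\Box$

**Remark 2.** In the situation of Theorem 0.2, Lang's conjecture predicts that all subvarieties of $X$ are of general type. We have proved this only in dimension at most 2. We also do not know whether the constant in Theorem 1.1 depends only on the gonality of $C$, nor where the true bound lies between $w+2$ and $(2w)^{cw}$.
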